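\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cBG{\mathscr{BG}}
\def\cL{\mathscr{L}}
\def\poly{\mathrm{poly}}

\begin{document}
\title{On the exact projection onto balanced games\\ and combinatorial polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the balanced game closest to a given $n$-player game, for an
arbitrarily weighted $L_2$ or $L_1$ distance, can be computed exactly with
$2^n\poly(n)$ arithmetic operations. This follows from a general theorem.
Consider a sum of convex piecewise quadratic functions of integer linear forms
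in $n$ variables, with $m$ pieces in total and forms with entries bounded by
$M$. We minimize it exactly and deterministically with
$m\cdot\poly(n,\log m,\log M)$ operations, whatever the coefficients and
breakpoints of the pieces. The minimization may be restricted to a polyhedron
with integer data bounded by $M$ and given by a separation oracle. This extends
the theorems of Tardos and of Frank and Tardos from linear to separable convex
quadratic objectives, and the theorem of V\'egh on quadratic flows from networks
to all combinatorial matrices.
\end{abstract}

{\bf MSC subject classification:} Primary 90C20, Secondary 91A12, 90C27

{\bf OR/MS subject classification:} Programming: Quadratic, Games/group
decisions: Cooperative

\section{Introduction}
A cooperative game on a set $N$ of $n$ players is a real function $v$ on the
subsets of $N$ with $v(\varnothing)=0$. Its core consists of the ways of dividing
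$v(N)$ which give each coalition $S$ at least $v(S)$. The games with a nonempty
core are the balanced games of Bondareva \cite{bon} and Shapley \cite{sha}.
Garc\'ia-Segador, Grabisch and Miranda \cite{ggm} determined the facets and
extremal rays of the polyhedron formed by these games. Their purpose was to
prepare for the projection problem: given a game with an empty core, find the
nearest balanced game, for the $L_2$ or the $L_1$ distance. With Laplace Mermoud
\cite{gglm}, they later reduced the weighted $L_2$ problem to a minimization in
$n$ variables, and proposed an algorithm which works in practice for up to 20
players.

We solve the projection problem exactly. The number of operations does not depend
on the values of the game or on the weights, and it is linear in the number of
coalitions, up to a factor polynomial in $n$.

\medskip

The difficulty is not specific to games. Call a matrix {\it combinatorial} if its
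entries are integers whose length is polynomial in its dimensions. Tardos
\cite{tar} proved that linear programs with a combinatorial matrix can be solved
in strongly polynomial time, for arbitrary costs and right-hand sides. Frank and
Tardos \cite{ft} handled arbitrary costs over polyhedra given by an oracle. The
class of tractable linear programs has grown since then; see \cite{dknov}.

Less is known for quadratic objectives. Convex quadratic programming is
polynomial \cite{ktk}, but the number of operations depends on the length of the
data. Granot and Skorin-Kapov \cite{gsk} removed the dependence on the right-hand
side and on the linear term for strictly convex problems, but not the dependence
on the quadratic coefficients. The algorithm of Hochbaum and Shanthikumar
\cite{hs} for separable convex objectives is not strongly polynomial either.
Arbitrary quadratic coefficients, that is, arbitrary weights in a projection,
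have been handled for special structures: base polytopes \cite{fuj}, a fixed
number of constraints \cite{mt}, and network flows. The last result, due to
V\'egh \cite{veg}, answered a question of Hochbaum \cite{hoc} and is the closest
to ours. We know of no earlier strongly polynomial algorithm for a general matrix
with entries $0,\pm1$.

Our main result, Theorem~\ref{th:main}, gives such an algorithm for every
combinatorial matrix and every separable convex piecewise quadratic objective.
It also covers polyhedra given by an oracle, and its cost is nearly linear in the
number of pieces. Besides the projection problem for games, it applies for
instance to multicommodity flows with quadratic costs and to weighted projections
onto matching polytopes.

\medskip

The proof has three parts. We first show that the Frank--Tardos rounding of a
gradient gives a cut whose depth is proportional to the distance from the
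minimizer, however badly the objective is conditioned. Combined with parametric
search, this reduces the error of any given point by any prescribed factor. We
then construct trial points whose error is so small that one such reduction
locates the minimizer with respect to many breakpoints at once. Lastly, we treat
implicit constraints by finding the optimal face one direction at a time.

Several ingredients are borrowed. The use of trial points to jump between scales
is due to V\'egh \cite{veg}. Proximity arguments based on conformal
decompositions go back to \cite{hs}, parametric search is due to Megiddo
\cite{meg79}, and discarding constraints by means of medians is in the spirit of
\cite{meg84}.

Section~\ref{sec:bc} states the main theorem and collects the tools.
Sections~\ref{sec:app}, \ref{sec:rn} and \ref{sec:cone} contain the three parts
of the proof for smooth strictly convex objectives, and Section~\ref{sec:gen}
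removes this restriction. Applications are in Section~\ref{sec:appl} and open
questions in Section~\ref{sec:con}.

\section{Basic concepts}\label{sec:bc}

\subsection{The problem}
We write $\|\cdot\|$ for the maximum norm. Let $M\geqslant2$ be an integer. We
consider the problem
\begin{equation}\label{eq:Q}
\min_{x\in P}\ F(x),\qquad F(x)=\sum_j f_j(a_j\cdot x),
\end{equation}
with the following data.
\begin{enumerate}
\item Each $a_j$ belongs to $\ZZ^n$ and $\|a_j\|\leqslant M$.
\item Each $f_j$ is convex and continuous on a nonempty closed interval, and
  equals $+\infty$ outside it. The interval is divided into finitely many
  {\it pieces}, on each of which $f_j$ is a polynomial of degree at most 2. The
  endpoints and coefficients of the pieces are arbitrary real numbers. The total
  number of pieces is at most $m$, where $m\geqslant2$.
\item $P\subseteq\RR^n$ is a nonempty polyhedron defined by inequalities whose
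  coefficients and right-hand sides are integers in $[-M,M]$. There may be
  exponentially many of them, and $P$ is given by a separation oracle. The case
  $P=\RR^n$ is allowed.
\end{enumerate}
An explicit constraint $a_j\cdot x\leqslant b_j$ with an arbitrary right-hand side
is expressed by taking $f_j=0$ on $(-\infty,b_j]$.

An {\it operation} is an addition, subtraction, multiplication, division or
comparison. Except in statements about games, $\poly$ denotes a quantity bounded
by a polynomial in $n$, $\log m$ and $\log M$. A rational number or vector is
{\it short} if its encoding length is $\poly$. A polynomial-time computation on
short data costs $\poly$ operations. As usual, the oracle gives short answers to
short queries.

\begin{theorem}\label{th:main}
There is a deterministic algorithm which finds a minimizer of (\ref{eq:Q}), or
reports that there is none, using $m\cdot\poly$ operations and $\poly$ oracle
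calls at short points. If the data are rational, all numbers computed have length
polynomial in the length of the input.
\end{theorem}

\subsection{Tools}
We use three published results.
\begin{enumerate}
\item[(T1)] For polyhedra defined by short inequalities, separation and linear
  optimization are equivalent in oracle-polynomial time. With either oracle one
  can find a point or certify emptiness, compute the affine hull, and write a
  short point of a polytope as a convex combination of at most $n+1$ vertices
  \cite[Theorem 6.4.9 and Section 6.5]{gls}.
\item[(T2)] Given a rational $\tau\in(0,1)$, the central-cut ellipsoid method
  \cite[Theorem 3.2.1]{gls} produces $\nu$ rational points $z$, each of which is
  answered by a nonzero vector $h(z)$, such that
  \[
  \{u\in[-3,3]^n: h(z)\cdot(u-z)\leqslant0\text{ for all these }z\}
  \]
  contains no cube of half-side $\tau/\nu$. Both $\nu$ and the lengths of the
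  points are polynomial in $n$ and $\log(1/\tau)$. (The factor $\nu$ can be
  afforded because the number of steps is logarithmic in the target volume.)
\item[(T3)] Given a rational vector $\alpha$ and a rational $\xi\in(0,1)$, one can
  find in polynomial time $v\in\ZZ^n$ and an integer
  $1\leqslant q\leqslant2^{n^2}\xi^{-n}$ with $\|q\alpha-v\|\leqslant\xi$
  \cite[Proposition 1.39]{lll}.
\end{enumerate}

Put $\Delta=(nM)^n$. The first lemma is the standard conformal decomposition.

\begin{lemma}\label{lem:conf}
Let $H$ be a set of integer vectors of norm at most $M$ spanning $\RR^n$, and let
$d\neq0$. Then $d=\sum_i\mu_ig_i$ with at most $n$ terms, where $\mu_i>0$,
$g_i\in\ZZ^n\setminus\{0\}$, $\|g_i\|\leqslant\Delta$, and for all $h\in H$ the
number $h\cdot g_i$ is zero or has the sign of $h\cdot d$.
\end{lemma}
\begin{proof}
The vectors satisfying these sign conditions form a pointed cone containing $d$.
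Each extremal ray lies on $n-1$ independent hyperplanes $h\cdot u=0$, so it is
spanned by a vector of minors, of norm at most $\Delta$. Carath\'eodory's theorem
concludes.
\end{proof}

We say that this decomposition is {\it conformal for $H$}. Note that
$\|d\|\leqslant\Delta\sum_i\mu_i$, and that $h\cdot g_i\neq0$ implies
$\mu_i\leqslant|h\cdot d|$.

The second lemma is due to Frank and Tardos \cite{ft}. We recall the proof because
we need to know how the input is accessed.

\begin{lemma}\label{lem:ft}
There are a short integer $\Theta$, depending only on $n$ and $M$, and an
algorithm which maps each $w\in\RR^n$ to a nonzero $\tilde w\in\ZZ^n$ with
$\|\tilde w\|_1\leqslant\Theta$, such that
\[
g\in\ZZ^n,\quad \|g\|\leqslant\Delta,\quad w\cdot g<0\quad\Longrightarrow\quad
\tilde w\cdot g\leqslant-1 .
\]
It uses $\poly$ operations, and it accesses $w$ only by asking for the signs of
linear forms in $w$ with short coefficients.
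\end{lemma}
\begin{proof}
If $w=0$, return a unit vector. Otherwise put $\xi=1/(4n\Delta)$ and
$Q=2^{n^2}\xi^{-n}$. Bisection gives a short vector $\alpha$ within distance
$\xi/Q$ of $w/\|w\|$. Take $q,v$ from (T3), and put $\lambda=\|w\|/q$ and
$w'=w-\lambda v$. Then $\|w'\|\leqslant2\xi\lambda$ and $\|v\|\leqslant Q$. If
$w_l\in\{0,\pm\|w\|\}$, then $w_l/\lambda$ is an integer at distance less than 1
from $v_l$, so $w'_l=0$. Hence $w'$ has a smaller support than $w$. Repeating with
$w'$, we get $w=\sum_{i=1}^p\lambda_iv_i$ with $p\leqslant n$.

Let $g$ be an integer vector with $\|g\|\leqslant\Delta$ and $w\cdot g\neq0$, and
let $i$ be the first index with $v_i\cdot g\neq0$. The remainder after step $i$
contributes at most $2\xi\lambda_in\Delta=\lambda_i/2$ to $w\cdot g$. So
$w\cdot g$ has the sign of $v_i\cdot g$. With $B=2nQ\Delta+1$, the same holds for
$\tilde w=\sum_iB^{p-i}v_i$, which is therefore nonzero. We may take
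$\Theta=B^n$.

Once the position and the sign of a largest coordinate are known at each step,
the coordinates of the remainders are linear forms in $w$ with short coefficients.
All comparisons are thus of the stated kind.
\end{proof}

\section{Approximating the minimizer}\label{sec:app}
We call $F$ {\it regular} if the $a_j$ span $\RR^n$ and each $f_j$ is finite and
differentiable on $\RR$, with a strictly increasing derivative $\phi_j$. Then $F$
is strictly convex and coercive. Its gradient
$\nabla F(x)=\sum_j\phi_j(a_j\cdot x)a_j$ can be evaluated in $O(mn)$ operations.

In this section $F$ is regular and $C$ is a full-dimensional cone, possibly
$\RR^n$, given by a separation oracle. We assume that $C$ is defined by
inequalities $h\cdot x\leqslant0$ with $h$ integer and $\|h\|\leqslant M$. We
denote by $x^*$ the minimizer of $F$ on $C$.

\subsection{Sensitivity and deep cuts}
Let $g$ occur in a decomposition of $y-x$ which is conformal for the $a_j$. Then
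\begin{equation}\label{eq:mon}
\big(\nabla F(y)-\nabla F(x)\big)\cdot g
=\sum_j\big(\phi_j(a_j\cdot y)-\phi_j(a_j\cdot x)\big)(a_j\cdot g)>0 .
\end{equation}
Indeed, each term with $a_j\cdot g\neq0$ is positive, and there is at least one.
The next two lemmas rest on this inequality, and their constants do not depend on
the $f_j$.

\begin{lemma}\label{lem:sens}
Let $E$ be a set of integer vectors of norm at most $M$, and let $E^\perp$ be its
orthogonal subspace. If $x\neq y$ and $\nabla F(y)-\nabla F(x)$ is orthogonal to
$E^\perp$, then some $e\in E$ satisfies
$\|y-x\|\leqslant n\Delta\,|e\cdot(y-x)|$.
\end{lemma}
\begin{proof}
Decompose $y-x$ conformally for $E$ and the $a_j$, and let $\mu g$ be the term
with the largest coefficient. By (\ref{eq:mon}), $g\notin E^\perp$. So
$e\cdot g\neq0$ for some $e\in E$, and
$\|y-x\|\leqslant n\Delta\mu\leqslant n\Delta|e\cdot(y-x)|$.
\end{proof}

\begin{lemma}\label{lem:deep}
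Let $x\in C$, and let $\tilde w$ be obtained from $\nabla F(x)$ by
Lemma~\ref{lem:ft}. Then
\[
\tilde w\cdot(x^*-x)\leqslant-\|x^*-x\|/\Delta .
\]
\end{lemma}
\begin{proof}
We may assume $x\neq x^*$. Decompose $x^*-x=\sum_i\mu_ig_i$ conformally for the
$a_j$ and the vectors $h$ defining $C$. For each such $h$, the number
$h\cdot(x^*-\mu_ig_i)$ lies between $h\cdot x^*$ and $h\cdot x$. Hence
$x^*-\mu_ig_i\in C$, and optimality gives $\nabla F(x^*)\cdot g_i\leqslant0$. By
(\ref{eq:mon}), $\nabla F(x)\cdot g_i<0$, so $\tilde w\cdot g_i\leqslant-1$.
Therefore $\tilde w\cdot(x^*-x)\leqslant-\sum_i\mu_i\leqslant-\|x^*-x\|/\Delta$.
\end{proof}

\subsection{Searching at a given scale}
In the rest of this section, $\hat x$ is a given point of the lineality space of
$C$, and $\delta\in(0,1)$ is short. We put $D=\|x^*-\hat x\|$, which is unknown.

\begin{proposition}\label{pr:loc}
Given $\rho>0$, with $m\cdot\poly$ operations we can either certify that
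$D>\rho$, or find a short $u\in C$ with
$\|x^*-\hat x-\rho u\|\leqslant\delta\rho$.
\end{proposition}
\begin{proof}
Put $u^*=(x^*-\hat x)/\rho\in C$. Run (T2) with
$\tau=\delta/(8n^2M\Delta^2\Theta)$. Answer a point $z\notin C$ by a separating
vector. Answer a point $z\in C$ by the rounding $\tilde w_z$ of
$\nabla F(\hat x+\rho z)$. Let $Z$ be the set of points of the second kind, and
define
\[
X=\big\{u\in C:\ \tilde w_z\cdot(u-z)\leqslant-\|u-z\|/\Delta
\ \text{ for all }z\in Z\big\}.
\]
This is a polyhedron defined by short inequalities, and it contains $u^*$ by
Lemma~\ref{lem:deep}. We proceed in three steps.
\begin{enumerate}
\item We find a cube in $C$. Decompose a nonzero interior point of $C$
  conformally for the vectors defining $C$ and the unit vectors, and let $p_0$ be
  the sum of the $g_i$. Then $\|p_0\|\leqslant n\Delta$, and $h\cdot p_0\leqslant-1$
  for each nonzero $h$ defining $C$. So the cube $Y$ of center $p_0$ and half-side
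  $1/(nM)$ lies in $C$, and its points have norm at most $2n\Delta$.

\item We show that any two points of $X\cap[-2,2]^n$ are at distance less than
  $\delta$. Suppose not, and put $\eta=\delta/(4\nu)$. The points within distance
  $\eta$ of $Z$ cover a length at most $2\eta\nu=\delta/2$ of the segment joining
  the two points. So some point $p$ of this segment is at distance at least $\eta$
  from $Z$. As $p\in X$, we have $\tilde w_z\cdot(p-z)\leqslant-\eta/\Delta$ for
  all $z\in Z$.

  Consider the cube $p+\frac{\eta}{2n\Delta^2\Theta}Y$. It lies in $C$, so it
  satisfies the separating cuts. It lies within distance $\eta/(\Delta\Theta)$ of
  $p$, so it is contained in $[-3,3]^n$ and satisfies the cuts given by the
  $\tilde w_z$. Its half-side is $\tau/\nu$, which contradicts (T2).

\item Use (T1) to look for a short point $u\in X\cap[-1,1]^n$. If there is none,
  then $\|u^*\|>1$, that is, $D>\rho$. Otherwise $\|u^*-u\|<\delta$. If this
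  failed, the point of the segment $[u,u^*]$ at distance $\delta$ from $u$ would
  contradict Step 2.
\end{enumerate}
The cost is that of $\nu$ gradient evaluations plus $\poly$ operations.
\end{proof}

\subsection{Finding the scale}
No useful bound on $D$ is known in advance, so we cannot search for it by
bisection.

\begin{proposition}\label{pr:ref}
With $m\cdot\poly$ operations we can either certify that $\hat x=x^*$, or find
$\rho>0$ and a short $u\in C$ such that
\[
D\leqslant\rho\leqslant3D,\qquad \|x^*-\hat x-\rho u\|\leqslant\delta\rho .
\]
\end{proposition}
\begin{proof}
Call $\rho>0$ an {\it estimate} if $D\leqslant\rho\leqslant3D$. Once an estimate
is known, Proposition~\ref{pr:loc} provides $u$. So it suffices to find an
estimate or to certify that $D=0$.
\begin{enumerate}
\item To {\it test} a number $t>0$, apply Proposition~\ref{pr:loc} with radius $t$
  and accuracy $1/16$. If it certifies $D>t$, we know that $t<2D$. Otherwise it
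  returns $u$ with $|D-t\|u\||\leqslant t/16$. If $\|u\|\geqslant1/8$, then
  $t(\|u\|+1/16)$ is an estimate. If $\|u\|<1/8$, then $D<3t/16$, so $t>4D$.

  Thus a test either yields an estimate, or certifies one of the inequalities
  $t<2D$ and $t>4D$. By binary search, a list of at most $m$ numbers can be treated
  in the same way with $O(\log m)$ tests.

\item Run the procedure of Proposition~\ref{pr:loc}, with accuracy $1/16$, leaving
  the radius $\rho$ indeterminate. To evaluate $\nabla F(\hat x+\rho z)$, it
  compares the numbers $a_j\cdot(\hat x+\rho z)$ with the breakpoints of the $f_j$.
  This is one batch of at most $m$ comparisons. After that the gradient is an
  affine function of $\rho$, and Lemma~\ref{lem:ft} only asks for signs of linear
  forms in it. Hence $\rho$ influences the run only through the signs of
  expressions $\alpha+\beta\rho$ with known $\alpha,\beta$.

  If such an expression has no positive root, its sign is known. Otherwise test
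  its root $t$, treating each batch by binary search. If an estimate appears,
  stop. If $t<2D$, answer as for $\rho>t$. If $t>4D$, answer as for $\rho<t$. This
  takes $\poly$ tests in total.

\item Suppose that the run ends without an estimate and that $D>0$. All answers
  were then correct both for $\rho=2D$ and for $\rho=4D$. These two runs therefore
  return the same point $u$. But $\|u\|$ would be within $1/16$ of both $1/2$ and
  $1/4$, which is impossible. So $D=0$ whenever no estimate appears. \qedhere
\end{enumerate}
\end{proof}

\section{The case of $\RR^n$}\label{sec:rn}

\begin{theorem}\label{th:rn}
A regular function can be minimized on $\RR^n$ with $m\cdot\poly$ operations.
\end{theorem}

We ignore the constant terms, for which $a_j=0$. Each breakpoint $b$ of a function
$f_j$ defines a {\it wall} $\omega$, with normal $a_\omega=a_j$ and residual
$r_\omega(x)=a_j\cdot x-b$. The algorithm maintains a set $T$ of {\it undecided}
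walls. For every other wall, it knows that $r_\omega(x^*)\neq0$ and it knows the
sign.

\subsection{Packing bases}
Let $T\neq\varnothing$ have $t$ elements, and let $\cL$ be the span of its normals,
of dimension $r$. A {\it basis} is a set of $r$ walls of $T$ whose normals span
$\cL$. Let $\Phi(T)$ be the product of the nonzero eigenvalues of
$G=\sum_{\omega\in T}a_\omega a_\omega^\top$, and put $\Psi(T)=t\,\Phi(T)$. The
number $\Phi(T)$ is a coefficient of the characteristic polynomial of $G$, up to
sign, hence a positive integer. It is at most $(\operatorname{tr}G)^r$, so
\begin{equation}\label{eq:psi}
1\leqslant\Psi(T)\leqslant m(mnM^2)^n .
\end{equation}

\begin{lemma}\label{lem:pack}
With $m\cdot\poly$ operations we can find bases $I_1,\ldots,I_p$, with $p$ odd and
$p\leqslant2t$, having the following property. If $R\subseteq T$ meets more than
half of them, then either the normals of $T\setminus R$ do not span $\cL$, or
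$\Psi(T\setminus R)\leqslant e^{-1/(4n)}\Psi(T)$.
\end{lemma}
\begin{proof}
Regard $G$ as an invertible operator on $\cL$. Put $\bar a_\omega=G^{-1/2}a_\omega$
and $\sigma_\omega=\|\bar a_\omega\|_2^2=a_\omega\cdot G^{-1}a_\omega$. The
$\sigma_\omega$ are short rationals. The sum
$\sum_T\bar a_\omega\bar a_\omega^\top$ is the identity of $\cL$, so
$\sum_T\sigma_\omega=r$. Let $V$ be a proper subspace of $\cL$, and let $y\in\cL$
be a Euclidean unit vector orthogonal to $G^{-1/2}V$. Then
\begin{equation}\label{eq:cocirc}
1=\sum_{\omega\in T}(y\cdot\bar a_\omega)^2
\leqslant\sum_{\omega:\,a_\omega\notin V}\sigma_\omega .
\end{equation}

Make $\lceil t\sigma_\omega\rceil$ copies of each wall, which gives at most
$(r+1)t$ copies. Start with empty sets $I_1,I_2,\ldots$, and put each copy in turn
into the first set whose span does not contain its normal. The spans remain nested
and decreasing, so this set can be found by binary search.

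At the end, let $I_1,\ldots,I_{p'}$ be the sets which are bases, so that
$p'\leqslant2t$. Let $V$ be the span of $I_{p'+1}$. By (\ref{eq:cocirc}), at least
$t$ copies have their normal outside $V$. They all lie in the first $p'$ sets, so
$p'\geqslant t/r$. Discarding one basis if $p'$ is even leaves an odd number
$p\geqslant t/(2n)$ of bases.

If $R$ meets more than $p/2$ bases, then
$\sum_R(t\sigma_\omega+1)\geqslant t/(4n)$. If the normals of $T\setminus R$ still
span $\cL$, we obtain
\[
\frac{\Psi(T\setminus R)}{\Psi(T)}
=\Big(1-\frac{|R|}t\Big)\det\Big(\mathrm{Id}_{\cL}-\sum_R\bar a_\omega\bar a_\omega^\top\Big)
\leqslant\exp\Big(-\frac{|R|}t-\sum_R\sigma_\omega\Big)\leqslant e^{-1/(4n)} .\qedhere
\]
\end{proof}

\subsection{The algorithm}
If all walls of $f_j$ are decided, we know the piece of $f_j$ which contains
$a_j\cdot x^*$. Let $\tilde F$ be obtained from $F$ by replacing each such $f_j$
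with the polynomial of that piece. Then $\tilde F$ is regular and
$\nabla\tilde F(x^*)=0$. The remaining terms are constant along $\cL^\perp$. Hence
minimizing $\tilde F$ on a translate of $\cL^\perp$ amounts to solving a linear
system.

\begin{algorithm}[h]
\caption{Minimization of a regular function on $\RR^n$}\label{alg}
\begin{algorithmic}
\State \textbf{Step 0:} Let $T$ be the set of all walls, and put
$\delta=1/(9n^3M^2\Delta^2)$.
\State \textbf{Step 1:} If $T=\varnothing$, \textbf{return} the minimizer of
$\tilde F$. Otherwise compute $I_1,\ldots,I_p$ by Lemma~\ref{lem:pack}.
\State \textbf{Step 2:} For each $k$, let $y^k$ be the point of $\cL$ lying on all
walls of $I_k$. Let $y$ be the coordinatewise median of $y^1,\ldots,y^p$.
\State \textbf{Step 3:} Let $\hat x$ minimize $\tilde F$ on $y+\cL^\perp$.
\State \textbf{Step 4:} Apply Proposition~\ref{pr:ref} to $F$, $\hat x$ and
$\delta$, with $C=\RR^n$. If $\hat x=x^*$, \textbf{return} $\hat x$. Otherwise put
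$x'=\hat x+\rho u$.
\State \textbf{Step 5:} Remove from $T$ each wall with
$|r_\omega(x')|>nM\delta\rho$, and record the sign of $r_\omega(x')$. Go to Step 1.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{th:rn}]
We analyze Algorithm~\ref{alg}. In Step 5 we have
$|r_\omega(x')-r_\omega(x^*)|\leqslant nM\delta\rho$, so the recorded signs are
correct. Each round costs $m\cdot\poly$ operations. It remains to bound the number
of rounds.

Fix a round which reaches Step 5. Put $s_k=\max_{\omega\in I_k}|r_\omega(x^*)|$, and
let $s$ be the median of $s_1,\ldots,s_p$. Let $y^*$ be the orthogonal projection
of $x^*$ on $\cL$.
\begin{enumerate}
\item The integer matrix formed by the normals of $I_k$ has $r$ nonzero singular
  values. Each is at most $nM$ and their product is at least 1, so each is at least
  $(nM)^{1-n}$. The matrix maps $y^*-y^k\in\cL$ to the vector of residuals
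  $r_\omega(x^*)$, $\omega\in I_k$. Hence
  \[
  \|y^k-y^*\|\leqslant\sqrt n\,(nM)^{n-1}s_k\leqslant\Delta s_k .
  \]
  More than half of the $s_k$ are at most $s$, so $\|y-y^*\|\leqslant\Delta s$.

\item For $\omega\in T$ we get
  $|a_\omega\cdot(\hat x-x^*)|=|a_\omega\cdot(y-y^*)|\leqslant nM\Delta s$. The
  gradients of $\tilde F$ at $\hat x$ and at $x^*$ are both orthogonal to
  $\cL^\perp$. Lemma~\ref{lem:sens}, applied to $\tilde F$ and the normals of $T$,
  gives
  \[
  0<D=\|\hat x-x^*\|\leqslant n^2M\Delta^2s .
  \]

\item Since $\rho\leqslant3D$, it follows that $nM\delta\rho\leqslant s/3$. Every
  wall of $T$ with $|r_\omega(x^*)|\geqslant s$ thus has
  $|r_\omega(x')|\geqslant2s/3$ and is removed. More than half of the $s_k$ are at
  least $s$, so the removed walls meet more than half of the bases.
\end{enumerate}
By Lemma~\ref{lem:pack}, each round either lowers $\dim\cL$, or multiplies
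$\Psi(T)$ by at most $e^{-1/(4n)}$. By (\ref{eq:psi}), there are
$O(n^3\log(mnM))$ rounds.
\end{proof}

\section{The case of a cone given by an oracle}\label{sec:cone}

\begin{theorem}\label{th:cone}
Let $K$ be a full-dimensional cone defined by short inequalities and given by a
separation oracle. A regular function can be minimized on $K$ with $m\cdot\poly$
operations and $\poly$ oracle calls.
\end{theorem}
\begin{proof}
Call {\it generators} the primitive integer multiples of the nonzero vertices of
$K\cap[-1,1]^n$. They are short and they generate $K$. We enlarge $M$ so that it
also bounds all minors of the matrix of generators; $\log M$ remains $\poly$.

Let $L$ be a subspace spanned by generators. Then $L=E^\perp$ for a set $E$ of
integer vectors of norm at most $M$. The cone $C=K+L$ is defined by such vectors
too. Linear optimization over $C$ reduces to linear optimization over $K$, so (T1)
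provides a separation oracle for $C$.

Let $x^*$ be the minimizer on $K$. We maintain $L$, starting from $\{0\}$, so that
$\nabla F(x^*)$ is orthogonal to $L$. Then $x^*$ also minimizes $F$ on $C$. One
iteration goes as follows.
\begin{enumerate}
\item Compute the minimizer $\hat x$ of $F$ on $L$. In a basis of $L$ formed by
  generators, the restriction of $F$ is regular and its forms are short, so
  Theorem~\ref{th:rn} applies. Then apply Proposition~\ref{pr:ref} on $C$, with
  $\delta=1/(12n^4M^3\Delta)$. If $\hat x=x^*$, stop.

\item Otherwise put $u^*=(x^*-\hat x)/\rho$. We have $\|u^*\|\geqslant1/3$, and we
  know a short $u\in C$ with $\|u-u^*\|\leqslant\delta$. The gradients at $\hat x$
  and at $x^*$ are both orthogonal to $L$. By Lemma~\ref{lem:sens}, some $e\in E$
  satisfies $|e\cdot u^*|\geqslant1/(3n\Delta)$, whence
  $|e\cdot u|\geqslant1/(4n\Delta)$.

\item By (T1), write $u=l+\sum_i\mu_ig_i$ with $l\in L$, $\mu_i\geqslant0$, and at
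  most $n+1$ generators $g_i\notin L$. Let $\mu g$ be the term with the largest
  coefficient. Since $e\cdot l=0$ and $|e\cdot g_i|\leqslant nM^2$, we get
  \[
  \mu\geqslant\frac1{8n^3M^2\Delta}>nM\delta .
  \]

\item Let $h\cdot x\leqslant0$ be an inequality defining $C$ with $h\cdot g\neq0$.
  Then $h\cdot u\leqslant-\mu$, so $h\cdot u^*\leqslant-\mu+nM\delta<0$. As
  $\hat x\in L$, we have $h\cdot x^*=\rho\,h\cdot u^*<0$. Thus every inequality
  which is tight at $x^*$ vanishes on $g$. Both $g$ and $-g$ are feasible
  directions at $x^*$ in $C$, so $\nabla F(x^*)\cdot g=0$. We replace $L$ by
  $L+\RR g$.
\end{enumerate}
The dimension of $L$ increases each time, so there are at most $n+1$ iterations.
\end{proof}

\section{The general case}\label{sec:gen}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We reduce to Theorem~\ref{th:cone} in four steps.

\medskip\noindent
{\it 1. Homogenization.} Let $K$ be the closure of the cone over $P\times\{1\}$. It
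is defined by short inequalities, and linear optimization over $K$ reduces to
linear optimization over $P$. Add to $F$ a term forcing the new coordinate to equal
1. Using (T1), pass to coordinates on the span of $K$, and clear the denominators of
the forms by rescaling the arguments of the $f_j$. Add the unit vectors as forms,
with zero functions. The new value of $\log M$ is $\poly$. We may thus assume that
we minimize on a full-dimensional cone $K$ and that the $a_j$ span $\RR^n$.

\medskip\noindent
{\it 2. Smoothing.} Let $J_j$ be the interval on which $f_j$ is finite. Extend
$f_j|_{J_j}$ to a finite convex function $\bar f_j$ by prolonging its end pieces, or
by a constant if $J_j$ is a point. Then $\bar f_j$ is a differentiable convex
piecewise quadratic function plus a positive combination of functions $(t-b)_+$.

For $\varepsilon>0$, replace each $(t-b)_+$ by the function which vanishes for
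$t\leqslant b$ and has derivative $\min\{1,(t-b)/\varepsilon^2\}$ for $t\geqslant b$.
This lowers it by at most $\varepsilon^2/2$. Then add
$\varepsilon t^2/2+\operatorname{dist}(t,J_j)^2/(2\varepsilon^2)$. We obtain a regular
function $F_\varepsilon$ with $O(m)$ pieces. Put
\[
\bar F(x)=\sum_j\bar f_j(a_j\cdot x),\quad
R(x)=\frac12\sum_j(a_j\cdot x)^2,\quad
s(x)^2=\sum_j\operatorname{dist}(a_j\cdot x,J_j)^2 .
\]
For a constant $\kappa$ independent of $x$ and $\varepsilon$,
\begin{equation}\label{eq:sm}
-\kappa\varepsilon^2\leqslant F_\varepsilon(x)-\bar F(x)-\varepsilon R(x)
-\frac{s(x)^2}{2\varepsilon^2}\leqslant0 .
\end{equation}
Let $x_\varepsilon$ minimize $F_\varepsilon$ on $K$. A point $x\in K$ is feasible for
the original problem if and only if $s(x)=0$.

Suppose that $x_\varepsilon$ tends to a feasible point as $\varepsilon\to0$. For every
feasible $x$, (\ref{eq:sm}) gives
$\bar F(x_\varepsilon)-\kappa\varepsilon^2\leqslant F_\varepsilon(x_\varepsilon)
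\leqslant\bar F(x)+\varepsilon R(x)$. So the limit is a minimizer.

Conversely, suppose that a minimizer $x^\circ$ exists. The constraints are affine, so
Lagrange multipliers exist \cite[Theorem 28.2]{roc}. They give $\lambda\geqslant0$ such
that $\bar F(x)\geqslant\bar F(x^\circ)-\lambda s(x)$ on $K$. From
$F_\varepsilon(x_\varepsilon)\leqslant F_\varepsilon(x^\circ)$ and (\ref{eq:sm}) we
deduce
\[
\varepsilon R(x_\varepsilon)+\frac{(s(x_\varepsilon)-\lambda\varepsilon^2)^2}{2\varepsilon^2}
\leqslant\varepsilon R(x^\circ)+\Big(\kappa+\frac{\lambda^2}2\Big)\varepsilon^2 .
\]
Hence $x_\varepsilon$ stays bounded and $s(x_\varepsilon)\to0$.

\medskip\noindent
{\it 3. Passing to the limit.} Run the algorithm of Theorem~\ref{th:cone} on
$F_\varepsilon$ with $\varepsilon$ indeterminate. Numbers are now rational functions of
$\varepsilon$. Resolve each comparison as for all sufficiently small $\varepsilon>0$,
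by looking at lowest-order coefficients. Every finite part of this run agrees with the
true run for all small $\varepsilon$. So it stops within the bound of
Theorem~\ref{th:cone}, and it returns a rational function which equals $x_\varepsilon$
for all small $\varepsilon$.

A rational function which is bounded near 0 has a limit at 0. By Step 2, the problem
therefore has a minimizer if and only if the output has a finite feasible limit, and
this limit is then a minimizer.

\medskip\noindent
{\it 4. Degrees and lengths.} Two rounds of Algorithm~\ref{alg} share only the set $T$
and the recorded signs. Two iterations in Theorem~\ref{th:cone} share only a list of
generators. It is therefore enough to examine one point $\hat x$ and the call to
Proposition~\ref{pr:ref} made with it.

The breakpoints and coefficients of $\varepsilon^2F_\varepsilon$ are polynomials of
bounded degree in $\varepsilon$, and so are the coordinates of the points $y^k$. By
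Cramer's rule, $\hat x$ is a vector of polynomials of degree $O(n)$ divided by a common
denominator of degree $O(n)$. These polynomials are computed by interpolation.

In Proposition~\ref{pr:ref}, each coefficient $\alpha$ or $\beta$ is a linear
combination, with short coefficients, of the data and of products of the data with
coordinates of $\hat x$. Every radius used is a short multiple of one quotient
$\alpha/\beta$. In each call to Proposition~\ref{pr:loc}, the numbers which are not
short are combinations of the same kind, with $\hat x+\rho z$ in place of $\hat x$.

Keeping these sums over their common denominators, all degrees are $O(n)$. Each
operation on rational functions thus costs $\poly$ ordinary operations. For rational
data, the same description shows that every coefficient has polynomial length: it is
obtained from sums of data and determinants by a bounded number of further stages of
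linear combination, multiplication and division.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{The closest balanced game}
For $x\in\RR^N$ we write $x(S)=\sum_{i\in S}x_i$. A game $v$ is balanced if and only if
some $x$ satisfies $x(N)=v(N)$ and $x(S)\geqslant v(S)$ for all $S$. As in \cite{ggm},
$\cBG(n)$ denotes the set of balanced games, $\cBG_\alpha(n)$ its subset where
$v(N)=\alpha$, and $\cBG_+(n)$ the set of nonnegative games in $\cBG_1(n)$.

\begin{corollary}\label{cor:bg}
Let $w$ be a game, let $\gamma_S>0$ be arbitrary weights, and let $k\in\{1,2\}$. A game
$v$ minimizing $\sum_S\gamma_S|v(S)-w(S)|^k$ over $\cBG(n)$, $\cBG_\alpha(n)$ or
$\cBG_+(n)$, together with a point of its core, can be computed with
$2^n\poly(n)$ operations.
\end{corollary}
\begin{proof}
We use the reduction of \cite{gglm}. Among the games having a given $x$ in their core,
the closest to $w$ has $v(N)=x(N)$ and $v(S)=\min\{w(S),x(S)\}$ for $S\neq N$. So for
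$\cBG(n)$ we have to minimize
\[
\gamma_N|x(N)-w(N)|^k+\sum_{\varnothing\neq S\subsetneq N}\gamma_S\big(w(S)-x(S)\big)_+^k .
\]
For $\cBG_\alpha(n)$, add the constraint $x(N)=\alpha$. For $\cBG_+(n)$, add $x(N)=1$ and
$x\geqslant0$, and take $v(S)=\min\{w(S)_+,x(S)\}$; this changes the objective only by a
constant. In each case Theorem~\ref{th:main} applies with $n$ variables, $m=O(2^n)$ and
$M=2$.
\end{proof}

The output has $2^n-1$ entries, so the bound is optimal up to the factor $\poly(n)$.

The monotone balanced games, singled out as a difficult class in \cite{ggm}, can be
treated without knowing the vertices of their polytope.

\begin{corollary}
For the same distances, the closest monotone balanced game, the closest convex game, the
closest totally balanced game and the closest exact game can each be computed in strongly
polynomial time, with $2^{O(n)}$ operations.
\end{corollary}
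\begin{proof}
Take the values $v(S)$ as variables. Add one payoff vector for monotone balanced games,
and one payoff vector per coalition for totally balanced or exact games (see \cite{gra}
for the definitions). Each class is then described by $2^{O(n)}$ linear constraints with
coefficients $0,\pm1$, and Theorem~\ref{th:main} applies.
\end{proof}

\subsection{Quadratic programming}
\begin{corollary}
Let $A$ be an integer matrix, and let $b$, $c$ and $q\geqslant0$ be arbitrary. The problem
\[
\min\Big\{\sum_i(c_ix_i+q_ix_i^2):\ Ax\leqslant b\Big\}
\]
can be solved with a number of operations polynomial in the encoding length of $A$ alone.
In particular, it is strongly polynomial for combinatorial matrices.
\end{corollary}

This is Theorem~\ref{th:main} with $P=\RR^n$. It covers totally unimodular matrices and
multicommodity flows. For example, the Wardrop equilibria of a multicommodity network with
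nonnegative nondecreasing affine latencies are the minimizers of a separable convex
quadratic function of the arc loads \cite{bmw}. One of them can therefore be computed in
strongly polynomial time.

The theorem also covers objectives $c\cdot x+x^\top Hx$ where $H$ is symmetric and
diagonally dominant with nonnegative diagonal. Indeed, $x^\top Hx$ is then a nonnegative
combination of the squares $x_i^2$ and $(x_i\pm x_j)^2$.

\begin{corollary}
Consider a family of 0-1 polytopes over which linear optimization is polynomial. Then every
separable convex piecewise quadratic function can be minimized over these polytopes in
strongly polynomial time.
\end{corollary}
\begin{proof}
A 0-1 polytope in $\RR^n$ is defined by integer inequalities with $\log M=O(n\log n)$, and
(T1) turns the optimization algorithm into a separation algorithm. It is called only at
short points.
\end{proof}

This gives, for instance, arbitrarily weighted Euclidean projections onto perfect matching
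polytopes and matroid intersection polytopes.

\section{Concluding remarks}\label{sec:con}
The projection problem which motivated \cite{ggm} can be solved exactly at a nearly optimal
cost, and the method uses nothing about games beyond the small coefficients of the core
constraints.

There are obstacles to weakening either hypothesis of Theorem~\ref{th:main}. With cubic
pieces the minimizer may be irrational, so it cannot be produced by the operations
considered here. Removing the dependence on $\log M$ would give a strongly polynomial
algorithm for general linear programming, which is Smale's ninth problem \cite{sma}.

Our algorithm relies on lattice reduction and on the ellipsoid method, and we have not tried
to optimize its exponents. We do not claim that it competes in practice with the method of
\cite{gglm}, and a practical algorithm with the same guarantee would be valuable. We also
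leave open the case of implicit constraints with arbitrary right-hand sides, such as the
intersection of the cores of two convex games given by value oracles.

\end{document}
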